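# The free factor graphs are uniformly hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free factor graph of the free group $F_n$ is $10^6$-hyperbolic for every $n\ge 3$. We also show that fold paths stay within a rank-independent distance of geodesics. The proof is elementary and extends to relative free factor graphs of free products.

## 1. Introduction

Let $F=F_n$ with $n\ge3$. The vertices of the *free factor graph* $FF_n$ are the conjugacy classes of nontrivial proper free factors of $F$. Two vertices are adjacent if they have nested representatives.

### Previous results

- Bestvina and Feighn [BF1] proved that $FF_n$ is hyperbolic and that folding paths project to reparametrized quasigeodesics.
- Handel and Mosher [HM1] proved that the free splitting complex $FS_n$ is hyperbolic. Other proofs are in [HH] and [BF2].
- Kapovich and Rafi [KR, Theorem 1.1] deduced hyperbolicity of $FF_n$ from that of $FS_n$. They also showed that the natural map $\tau\colon FS_n\to FF_n$ sends geodesics, and hence fold sequences, Hausdorff-close to geodesics.
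- Handel and Mosher [HM2, HM3] extended these results to free products $P_1*\dots*P_\kappa*F_N$, with constants depending on $\kappa$ and $N$.

In all these results the constants depend on the rank. Curve graphs, by contrast, are hyperbolic with a constant independent of the surface [A, B, CRS, HPW]. Clay, Qing and Rafi [CQR] proved a rank-independent fellow-travelling bound for surgery paths with the same endpoints. They call uniform hyperbolicity of the sphere graph, or of one of the other complexes associated to $\mathrm{Out}(F_n)$, "a central open question". To my knowledge, no rank-independent hyperbolicity constant was known for $FF_n$.

### New results

We settle this question for the free factor graph. Fold paths are defined in Section 2, and fold sequences in Section 6.

**Theorem A.** *For every $n\ge3$ the following hold.*

1. *In any geodesic triangle in $FF_n$ whose corners are vertices, each side lies in the $10^6$-neighbourhood of the other two.*
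2. *The image in $FF_n$ of any fold path is within Hausdorff distance $10^6$ of any geodesic joining its endpoints.*

**Theorem B.** *There is an absolute constant $C$ with the following property. For every $n\ge 3$ and every fold sequence $T_0\to\dots\to T_M$ of free splittings of $F_n$, the set $\{\tau(T_i)\}$ is within Hausdorff distance $C$ of any geodesic from $\tau(T_0)$ to $\tau(T_M)$.*

**Theorem C.** *There is an absolute constant $\delta$ such that the relative free factor graph of $P_1*\dots*P_\kappa*F_N$ is $\delta$-hyperbolic, for all nontrivial groups $P_i$ and all $\kappa,N$ with $\kappa+N\ge5$.*

Theorem A makes the first assertion of the Kapovich–Rafi theorem independent of the rank. Theorem B does the same for their second assertion, with fold sequences in place of geodesics of $FS_n$.

By [HM1], geodesics of $FS_n$ lie within some Hausdorff distance $h(n)$ of fold sequences. So Theorem B also recovers the second assertion as they state it, with a constant that depends on $n$ only through $h(n)$. I do not remove this last dependence, and I do not prove that $FS_n$ is uniformly hyperbolic.

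### Method

Bestvina and Feighn bound the distance from a loop to a marked graph linearly in the number of times the loop crosses an edge. We improve this to a logarithm *in base $n-1$* (Lemma 3.1). Any combinatorial loss that is polynomial in $n$ then costs only a bounded distance. Bounds that improve as the complexity grows play a similar role for curve graphs in [A, B].

We then give a new proof of hyperbolicity in which every loss is polynomial. Its main step is that two loops lying in a common proper free factor share long subwords (Lemma 3.2).

The use of long legal segments comes from [BF1], and the last step of Section 5 follows [MM]. The proof of Theorem A uses no earlier hyperbolicity theorem.

## 2. Graphs and folds

Put $q=n-1\ge2$, and let $d$ be the metric of $FF_n$.

A *class* is a nontrivial conjugacy class of $F$. It is *simple* if it is conjugate into a proper free factor. Inside $d(\cdot,\cdot)$, a simple class $z$ stands for the smallest free factor containing it. Thus $d(z,A)\le1$ whenever $z$ is conjugate into the proper free factor $A$.

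A *marked graph* $G$ is a finite connected graph without valence-one vertices, together with an identification $\pi_1G\cong F$ up to conjugacy. Valence-two vertices are allowed. Write $|G|$ for the number of edges. The graph has fewer than $|G|$ vertices, and at most $2q$ of them have valence at least three.

A *circle* is an embedded circle. A reduced edge path that is not an embedded arc has a subpath going once around a circle.

Write $z|G$ for the cyclically reduced loop representing $z$, viewed as a map from a subdivided $S^1$. A *segment* of a path or loop is its restriction to an arc made of edges. We allow the whole of $S^1$ cut open at a vertex. Segments are *disjoint* if their domains share no edge. A path *occurs* in a loop if it or its reverse is a segment. Crossings of edges are counted without orientation.

For a nonseparating edge $e$ of $G$, let $A_e=\pi_1(G-e)$. Fix one such factor and call it $\pi(G)$. Inside $d(\cdot,\cdot)$, the graph $G$ stands for $\pi(G)$.

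A *morphism* $H\to G$ of marked graphs sends vertices to vertices and edges to edges, and respects the markings. It is necessarily onto. A *fold* is a morphism that identifies just two edges, which have the same initial vertex and distinct terminal vertices.

**Lemma 2.1.**

(a) *If a class or nontrivial free factor $x$ is carried by a proper connected subgraph of $G$, then $x$ is conjugate into some $A_e$, and $d(x,G)\le3$. This applies to every circle.*

(b) *If $H\to G$ is a morphism and some edge of $G$ has at most $q$ preimages, then $d(H,G)\le6$. This applies to every fold.*

*Proof.* (a) The subgraph misses some nonseparating edge $e$. Indeed, if it misses a separating edge, then it lies on one side of that edge, and the other side contains a circle. Hence $d(x,A_e)\le1$.

For nonseparating edges $e$ and $e'$, the graph $G-e-e'$ has first Betti number at least $n-2\ge1$. So it contains a circle, and $d(A_e,A_{e'})\le2$.

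(b) After the preimages are deleted, $H$ still contains a circle $c$. The loop $c|G$ misses an edge. Apply (a) in both graphs. ∎

A path in $H$ is *legal* for a morphism $H\to G$ if its image is reduced. A *turn* at a vertex is a reduced path of length two centred at that vertex.

A **fold path** is a sequence of folds $H_0\to\dots\to H_k$ of marked graphs such that every vertex of $H_0$ has a turn that is legal for $H_0\to H_k$. Legal turns push forward, so each portion $H_i\to\dots\to H_j$ is again a fold path.

Any morphism with a legal turn at every vertex factors as a fold path. Indeed, by Stallings [S] it is a sequence of edge identifications followed by an immersion. Since the morphism is an isomorphism on $\pi_1$, the identifications are folds and the immersion is an isomorphism. The legal turns prevent valence-one vertices from appearing.

Let $A$ be a vertex of $FF_n$. An **$A$-path to $G$** is a fold path $H_0\to\dots\to H_k=G$ such that $H_0$ has a proper connected subgraph that has fundamental group $A$ and immerses in $G$.

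**Lemma 2.2.** *For all $A$ and $G$ there is an $A$-path to $G$.*

*Proof.* Take the core of the cover of $G$ corresponding to $A$, and choose a base vertex in it. Choose a basis of a complementary free factor. For each basis element, attach at the base vertex a subdivided loop that maps to the reduced closed path representing that element. The result is a morphism to $G$ with a legal turn at every vertex. Factor it into folds. ∎

Suppose $z$ is conjugate into $A$. Along an $A$-path, each loop $z|H_i$ maps to $z|G$ without cancellation. So every segment of $z|G$ *lifts* to a legal segment of each $z|H_i$. Also, $z|H_0$ misses an edge.

Given vertices $x,y$ of $FF_n$, take an $x$-path to a rose in which $y$ is a subrose. This is a fold path with
$$d(x,H_0)\le3,\qquad d(y,H_k)\le 3. \tag{1}$$
In particular, $FF_n$ is connected.

We need the following form of bounded cancellation [C].

**Lemma 2.3.** *Let $H\to G$ be a composition of at most $v$ folds. Let $\alpha$ be a reduced path or a cyclically reduced loop in $H$, and let $\alpha'$ be its tightened image. Take pairwise disjoint legal segments of $\alpha$, and delete $v$ edges from both ends of each. The images of the remaining nontrivial segments are pairwise disjoint segments of $\alpha'$.*

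*Proof.* By induction it suffices to treat one fold. Lift $\alpha$ to an arc or an axis in the universal cover. The lifted fold identifies edges only in adjacent pairs. Hence two edges of the lift have the same image only if they are consecutive.

Deleting all such pairs from the image leaves a path with no repeated edge, which is therefore reduced. No such pair lies inside a legal segment. So each legal segment loses at most its first and last edges. ∎

## 3. Three lemmas on simple classes

**Lemma 3.1 (logarithmic bound).** *Let $j\ge0$ be an integer. If $z$ is simple and $z|G$ crosses some edge fewer than $q^j$ times, then $d(z,G)\le6j+3$.*

*Proof.* The case $j=0$ is Lemma 2.1(a). Let $j\ge1$ and call the edge $e$. Choose a proper free factor $A$ containing $z$, and an $A$-path $H_0\to\dots\to H_k=G$.

If $e$ has at most $q$ preimages in $H_0$, then $d(z,G)\le3+6$ by Lemma 2.1.

Otherwise $e$ has exactly $q$ preimages in some $H_i$, because a fold changes the number of preimages by at most one. The crossings of $e$ by $z|G$ are distributed among these $q$ edges. So $z|H_i$ crosses one of them fewer than $q^{j-1}$ times. By induction $d(z,H_i)\le 6(j-1)+3$, and by Lemma 2.1(b) $d(H_i,G)\le6$. ∎

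**Lemma 3.2 (copying).** *Let $z$ and $z'$ be classes, possibly equal, each conjugate into a proper free factor $A$. Let $w$ be a segment of $z|G$ that crosses some edge of $G$ fewer than $q^j$ times. Suppose that*
$$d(z',G)>6j+21.$$
*Then $w$ is a concatenation of $m\le2q+1$ pieces, each of which occurs twice in $z'|G$. These $2m$ occurrences can be chosen pairwise disjoint.*

*Proof.* Take an $A$-path $H_0\to\dots\to H_k=G$. The loop $z'|H_0$ misses an edge. By Lemma 3.1, $z'|G$ crosses every edge at least twice. Let $i\ge1$ be the first index such that $z'|H_i$ crosses every edge at least twice. Lemma 3.1 gives $d(z',H_{i-1})\le9$, so
$$d(z',H_i)\le15.$$

Let $\tilde w$ be the lift of $w$ to $H_i$. Suppose that a subpath of $\tilde w$ goes once around a circle $c$. Then $c|G$ is the cyclic reduction of a closed subpath of $w$, so it crosses some edge fewer than $q^j$ times. By Lemmas 2.1 and 3.1,
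$$d(z',G)\le d(z',H_i)+d(H_i,c)+d(c,G)\le15+3+(6j+3).$$
This contradicts the hypothesis. Hence $\tilde w$ is an embedded arc.

Cut $\tilde w$ at the vertices of valence at least three. This gives at most $2q+1$ arcs with no edges in common, all of whose interior vertices have valence two. Whenever $z'|H_i$ crosses an edge of one of these arcs, it traverses the whole arc. So it traverses each arc at least twice, and all these traversals are disjoint segments. Their images in $z'|G$ are the required occurrences. ∎

**Lemma 3.3 (simple subwords lie near the path).** *Let $H_0\to\dots\to H_k=G$ be an $A$-path, and let $z$ be conjugate into $A$. If a closed segment of $z|G$ represents a simple class $u$, then $d(u,H_i)\le51$ for some $i$.*

*Proof.* After passing to a subsegment, we may assume that the segment $w$ is cyclically reduced. Its length $\ell$ is then the length of $u|G$. Let $w_i$ be its lift to $H_i$, which need not be closed.

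The path $w_0$ misses an edge. Let $i$ be the largest index such that $w_i$ crosses some edge of $H_i$ fewer than $q^5$ times. If $i=k$, then $d(u,G)\le33$ by Lemma 3.1.

Assume $i<k$, and put $H=H_i$ and $v=|H_{i+1}|$. The path $w_{i+1}$ crosses every edge at least $q^5$ times, so
$$\ell\ge q^5v. \tag{2}$$
The map $H\to G$ is a composition of $|H|-|G|\le v$ folds. Let $w'$ be $w_i$ with $2v$ edges deleted from each end.

*Claim: $w'$ is a segment of $u|H$.*

The endpoints of $w_i$ have the same image, and $H\to G$ is an isomorphism on $\pi_1$. So there is a reduced path $\nu$ from the end of $w_i$ to its start whose image is a null-homotopic loop. The loop $w_i\nu$ represents $u$. If $\nu$ is trivial, this loop is cyclically reduced, because its image is.

Otherwise, tighten $w_i\nu$ by cancelling edges of $w_i$ against edges of $\nu$ at the two junctions. Every loop in $H$ representing $u$ has length at least $\ell$. So at most half of the edges of $\nu$ can be cancelled, and $\nu$ is never exhausted.

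The part of $\nu$ cancelled at either junction is legal, since its reverse is a subpath of $w_i$. The image of $\nu$ tightens to a point, so by Lemma 2.3 this part has length at most $2v$. Since $\ell>4v$, the claim follows.

Now suppose $d(u,H)>51=6\cdot5+21$. Apply Lemma 3.2 in $H$ to the segment $w'$, with both classes equal to $u$. We obtain $2m$ disjoint legal segments of $u|H$, of total length $2(\ell-4v)$, where $m\le2q+1$. The loop $u|G$ has length $\ell$, so Lemma 2.3 gives
$$\ell\ge2(\ell-4v)-4mv.$$
Thus $\ell\le(8q+12)v$. Since $8q+12<q^5$ for all $q\ge2$, this contradicts (2). ∎

## 4. Fellow travelling

Call a class $z$ *almost legal* for $H\to G$ if $z|H$, cut open at some vertex, is a legal path. The important feature of the next statement is that the bound $54$ does not depend on $d(z,B)$.

**Proposition 4.1.** *Let $H\to G$ be the composition of a fold path, and let $z$ be a simple class that is almost legal for it. Let $B$ be a vertex of $FF_n$ with*
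$$d(z,H)>19\,d(z,B)+33.$$
*Then every $B$-path to $G$ contains a graph within distance $54$ of $H$.*

*Proof.* Put $L=d(z,B)$, and let $A_0,\dots,A_L=B$ be a geodesic from $z$ to $B$. Put $z_0=z$. For $1\le s\le L$, choose a class $z_s$ in the smaller of $A_{s-1}$ and $A_s$. Then:

- $z_{s-1}$ and $z_s$ are both conjugate into $A_{s-1}$;
- $z_L$ is conjugate into $B$;
- $d(z,z_s)\le s$.

Put $j=3L+2$. For every $s$ we have
$$d(z_s,H)>18L+33=6j+21. \tag{3}$$

By Lemma 3.1, $z|H$ crosses every edge at least $q^j$ times. It therefore has a legal segment $w$ of length exactly $q^j|H|-1$. This segment crosses some edge fewer than $q^j$ times, and so do all its subpaths.

By (3), we can apply Lemma 3.2 in $H$ successively to the pairs $(z_0,z_1),\dots,(z_{L-1},z_L)$, keeping the longest piece each time. Since $2q+1\le q^3$, we obtain a subpath of $w$ that occurs in $z_L|H$ and has length at least
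$$\frac{q^j|H|-1}{q^{3L}}\ \ge\ q^2|H|-1\ \ge\ 3|H|.$$

Delete $|H|$ edges from each end of this subpath, and call the result $w'$. The map $H\to G$ consists of fewer than $|H|$ folds. So by Lemma 2.3 the image of $w'$ occurs in $z_L|G$.

The path $w'$ has length at least $|H|$, so some subpath of it goes once around a circle $c$. Thus $z_L|G$ has a closed segment representing the simple class $c^{\pm1}$. By Lemma 3.3, every $B$-path to $G$ passes within $51$ of $c$. Finally, $d(c,H)\le3$. ∎

## 5. Proof of Theorem A

Call an edge path in $FF_n$ *efficient* if each of its subpaths has length at most three times the distance between its endpoints. Put $R=10^5$.

**Proposition 5.1.** *Let $H_0\to\dots\to H_k$ be a fold path. Let $\beta$ be an efficient path from $x$ to $y$, where $d(x,H_0)\le3$ and $d(y,H_k)\le3$. Then every $H_i$ is within $R$ of $\beta$, and every point of $\beta$ is within $4R+9$ of some $H_i$.*

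*Proof.* Let $r=\max_i d(H_i,\beta)$, attained at $H=H_t$. Suppose that $r>R$.

*Step 1: a detour around $H$.* Let $a\le t$ be the largest index with $d(H_a,H)\ge2r$, and join $H_a$ to a nearest vertex of $\beta$ by a geodesic. If there is no such index, put $a=0$ and join $H_0$ to $x$ by a geodesic.

In both cases $d(H_a,H)\le2r+6$. The joining geodesic has length at most $r$ and stays at distance at least $r-3$ from $H$. Define $b\ge t$ and a geodesic from $H_b$ to $\beta$ symmetrically, and put $G=H_b$.

The two endpoints on $\beta$ are at distance at most $6r+12$. So the part of $\beta$ between them has length at most $18r+36$. We obtain a path from $H_a$ to $G$ of length at most $20r+36$.

Every vertex of $H_a$ has a turn that is legal for $H_a\to G$. So any legal path can be extended legally, and some legal path goes once around a circle $z$. The image of this path in $H$ is a legal closed path, whose cyclic reduction is $z|H$. Hence $z$ is almost legal for $H\to G$.

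Since $d(z,H_a)\le3$, there is a path $\alpha$ from $z$ to $\pi(G)$ that has length at most $20r+39$ and stays at distance at least $r-6$ from $H$.

*Step 2: moving along the detour.* Choose vertices $B_0,\dots,B_{760}$ on $\alpha$, starting at $z$ and ending at $\pi(G)$, with
$$d(B_s,B_{s+1})\le r/38+2.$$
Put $z_0=z$, and for $s\ge1$ choose a class $z_s$ in $B_s$.

We construct graphs $K_0,\dots,K_{760}$ with $d(K_s,H)\le54s$. Each $K_s$ comes with a fold path to $G$ for which $z_s$ is almost legal. Start with $K_0=H$.

Once $K_s$ is constructed, we have
$$d(z_s,K_s)\ \ge\ r-7-54\cdot760\ =\ r-41047\ >\ r/2+90. \tag{4}$$
If $s<760$, we also have
$$19\,d(z_s,B_{s+1})+33\ \le\ 19(r/38+3)+33\ =\ r/2+90.$$
So Proposition 4.1 gives a graph $K_{s+1}$ on a $B_{s+1}$-path to $G$ with $d(K_s,K_{s+1})\le54$. The loop $z_{s+1}|K_{s+1}$ maps to $G$ without cancellation, and the induction continues.

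The last class $z_{760}$ lies in $\pi(G)$, so $z_{760}|G$ misses an edge. Hence $z_{760}|K_{760}$ misses the preimages of that edge. This gives $d(z_{760},K_{760})\le3$, contradicting (4). Therefore $r\le R$.

*Step 3: the other inclusion.* Choose vertices $p_i$ of $\beta$ with $d(p_i,H_i)\le R$. Consecutive terms of $x,p_0,\dots,p_k,y$ are at distance at most $2R+6$. The subpaths of $\beta$ between consecutive terms cover $\beta$, and each has length at most $6R+18$. So every point of $\beta$ is within $3R+9$ of one of these terms, and hence within $4R+9$ of some $H_i$. ∎

*Proof of Theorem A.* Geodesics are efficient, so part 2 follows from Proposition 5.1.

For part 1, take a geodesic triangle with corners $x,y,w$. Let $p$ be a vertex of $[x,y]$ nearest to $w$. For $a\in[x,p]$ and $b\in[p,w]$ we have $d(b,p)\le d(a,b)$, and hence $d(a,p)\le2d(a,b)$. So the path $[x,p]\cup[p,w]$ is efficient.

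By (1), there is a fold path whose endpoints are within $3$ of $x$ and $w$. Apply Proposition 5.1 to this fold path twice, once with $[x,p]\cup[p,w]$ and once with $[x,w]$. It follows that $[x,p]$ lies within $5R+9$ of $[x,w]$. In the same way, $[p,y]$ lies within $5R+9$ of $[y,w]$. Since $5R+9<10^6$, this proves part 1. ∎

## 6. Proof of Theorem B

A *free splitting* is a minimal simplicial $F$-tree, not a point, with trivial edge stabilizers. Free splittings are the vertices of the barycentric subdivision $FS_n'$, and edges correspond to collapse maps. Let $\tau(T)$ be a vertex group of some one-edge collapse of $T$. This extends the map of [KR].

An equivariant piecewise linear map of free splittings is *foldable* if its domain is covered by open arcs on which it is injective. A *fold sequence* $T_0\to\dots\to T_M$ is a factorization of a foldable map into maps that each fold a pair of arcs with a common initial point. We use only two properties [HM3, §3]:

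- every composition $T_i\to T_j$ is foldable;
- consecutive terms are at distance at most $2$ in $FS_n'$.

The sequences used in [HM1] and [KR] have these properties.

Every free splitting $T$ is a collapse of the universal cover of a marked graph $G$. The vertex groups of $T$ and of its collapses are carried by proper connected subgraphs of $G$. So Lemma 2.1(a) gives three bounds:

- $\tau$ is $6$-Lipschitz on the vertices of $FS_n'$;
- $d(z,\tau(T))\le6$ for every class $z$ that is elliptic in $T$;
- $d(\tau(T),T/F)\le3$ if the action on $T$ is free.

Consider a fold sequence. Consecutive values of $\tau$ are at distance at most $12$. A class that is elliptic in one term is elliptic in all later terms. So the terms with non-free action form a final portion of the sequence, and its $\tau$-image has diameter at most $12$. By Theorem A(1), moving the endpoints of a geodesic a bounded distance moves the geodesic a uniformly bounded distance. We may therefore assume that all the actions are free.

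Put $G_i=T_i/F$. Subdivide $G_M$ at the images of all vertices and breakpoints, and pull this subdivision back to each $G_i$. The maps become morphisms, and every vertex of $G_0$ has a turn that is legal for $G_0\to G_M$. Factoring each $G_i\to G_{i+1}$ into folds gives a fold path through all the $G_i$.

We have $d(G_i,G_{i+1})\le18$. By Theorem A(2), the portion of the fold path between $G_i$ and $G_{i+1}$ stays within $10^6+18$ of $G_i$. So the whole fold path is uniformly Hausdorff-close to $\{\tau(T_i)\}$. By Theorem A, it is also uniformly Hausdorff-close to any geodesic from $\tau(T_0)$ to $\tau(T_M)$. ∎

## 7. Proof of Theorem C

Let $\Gamma=P_1*\dots*P_\kappa*F_N$ with $\kappa+N\ge5$. By Theorem A we may assume $\kappa\ge1$. Put $q=\kappa+N-2\ge3$.

An element or subgroup is *peripheral* if it is conjugate into some $P_i$. A *relative free factor* is a subgroup $A$ such that $\Gamma=A*B$ and each $P_i$ is conjugate into $A$ or $B$. By the Kurosh theorem, such a factor is a free product of a free group and conjugates of some of the $P_i$. Intersections of relative free factors are again relative free factors.

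The vertices of the *relative free factor graph* are the conjugacy classes of proper nonperipheral relative free factors. Edges are given by inclusion.

We go through Sections 2–5 and give each step that changes. The numerical constants change but remain absolute. From now on, "class" means nonperipheral conjugacy class, and "free factor" means nonperipheral relative free factor.

### Graphs and folds

A marked graph is now a quotient $G=T/\Gamma$. Here $T$ is a minimal simplicial $\Gamma$-tree without inversions, its edge stabilizers are trivial, and its nontrivial vertex stabilizers are the conjugates of the $P_i$. Call the vertices with nontrivial stabilizer *heavy*. Paths, turns and morphisms are taken in the trees, modulo $\Gamma$. The loop $z|G$ is the axis of $z$ modulo $z$.

If a morphism identifies two adjacent edges, they lie in different orbits, because edge stabilizers in the target are trivial. Identifying them equivariantly is a fold [BF3], and it reduces the number of edge orbits by one. So morphisms with a legal turn at every vertex factor as fold paths, as before. A fold still identifies edges only in adjacent pairs, so Lemma 2.3 and its proof are unchanged.

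For Lemma 2.2, write $\Gamma=A*Q_1*\dots*Q_s*F'$, where $F'$ is free and each $Q_i$ is conjugate to one of the peripheral factors. Choose a vertex $x$ of the minimal $A$-subtree $T_A$ that is fixed by no $Q_i$. Attach the following to $T_A/A$ at the image of $x$:

- for each element $g$ of a basis of $F'$, a loop mapping to $[x,gx]$;
- for each $i$, an arc mapping to $[x,\mathrm{Fix}(Q_i)]$, with vertex group $Q_i$ at its far end.

The resulting morphism has a legal turn at every vertex. At heavy vertices this is automatic.

### Circuits

A segment $[x,y]$ of $T$ *spans* a class $u$ if $u$ is represented in one of two ways:

- by an element $g$ with $gx=y$;
- by a product $pp'$, where $p$ and $p'$ are nontrivial and fix $x$ and $y$ respectively.

In either case $u|G$ crosses each edge at most twice as often as the segment does. If a legal segment spans $u$, then so does its image.

A *circuit* is a segment without heavy interior vertices that projects either once around a circle, or to an embedded arc with two heavy endpoints. Circuits take the place of circles, by the following facts.

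1. Every circuit spans a class carried by its image, and this image is a proper subgraph.
2. A circuit remains after any $q$ edges are deleted. Indeed, identifying all heavy vertices of $G$ gives a graph of rank $q+1$.
3. A reduced path containing no circuit meets heavy vertices at most once. Indeed, between consecutive heavy vertices it would project to a reduced path in the underlying graph, and so contain a circuit. Such a path is therefore a concatenation of at most two embedded arcs, and has length at most $2|G|$.
4. At most $2q+2$ vertices of $G$ are heavy or have valence at least three. This holds because $G$ has rank $N$ and at most $\kappa$ leaves.

### Lemmas 2.1 and 3.1

For an edge $e$, let $S_e$ be the set of nonperipheral fundamental groups of components of $G-e$. It is nonempty by fact 2.

Suppose $S_e$ has two members. Each contains a free factor that is either infinite cyclic or a free product of two peripheral factors. The free product of these two small factors is proper, since $\kappa+N\ge5$. Hence $S_e$ has diameter at most $4$.

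By fact 2, any two sets $S_e$ and $S_{e'}$ contain members at distance at most $2$. Choose $\pi(G)$ in some $S_e$. Lemma 2.1 now holds with $11$ and $22$ in place of $3$ and $6$. The proof of Lemma 3.1 then gives the bound $22j+11$.

### Lemma 3.2

The hypothesis becomes $d(z',G)>22j+121$. The conclusion becomes the following: *a subpath of $w$ of at least half its length is a concatenation of $m\le2q+3$ pieces, each of which occurs six times in $z'|G$, with all occurrences disjoint.*

To prove this, take the first $H_i$ in which $z'$ crosses every edge at least six times. Since $6\le q^2$, we have $d(z',H_i)\le55+22=77$.

Suppose the lift of $w$ contains a circuit, spanning a class $c$. Then $c|G$ crosses some edge fewer than $2q^j\le q^{j+1}$ times. Hence
$$d(z',G)\le77+11+22(j+1)+11=22j+121,$$
which contradicts the hypothesis.

By fact 3, at least half of the lift is therefore an embedded arc. Cut this arc at the vertices counted in fact 4, and conclude as before.

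### Lemma 3.3

The hypothesis becomes that the simple class $u$ is spanned by a segment $w$ of $z|G$. The bound $51$ becomes $22\cdot5+121=231$.

If $u$ is represented by $g$ and $w=[x,gx]$, first replace $w$ by its intersection with the axis of $g$. In both cases let $\ell$ be the length of $w$, so that $u|G$ has length at most $2\ell$. Choose $i$ as before. If $i=k$, then $u|G$ crosses some edge fewer than $q^6$ times, and Lemma 3.1 applies. Otherwise define $H$, $v$ and $w'$ as before.

We check the claim that $w'$ is a segment of $u|H$. In the first case its proof is unchanged.

In the second case, $u$ is represented by $pp'$. Let $x_H$ and $y_H$ be the fixed points of $p$ and $p'$ in the tree of $H$. The arcs joining $x_H$ and $y_H$ to the corresponding ends of $w_i$ have images that tighten to points. By Lemma 2.3, each of these arcs overlaps $w_i$ in at most $2v$ edges. So $w'$ lies in $[x_H,y_H]$, which is half of a fundamental domain for the axis of $pp'$.

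If $d(u,H)>231$, the new Lemma 3.2 and Lemma 2.3 give
$$2\ell\ge3(\ell-4v)-12mv.$$
Hence $\ell\le(24q+48)v<q^5v$, contradicting (2).

### Proposition 4.1

"Almost legal" now means that $z|H$ is a concatenation of at most two legal segments. Assume $d(z,H)>67L+165$, where $L=d(z,B)$. With $j=3L+2$, we then have $d(z_s,H)>22j+121$ for all $s$.

The loop $z|H$ crosses every edge at least $q^{j+1}$ times, so it has a legal segment of length $q^j|H|-1$. Each application of Lemma 3.2 divides the length by at most $2(2q+3)\le q^3$.

After trimming, the final path has length at least $(q^2-2)|H|-1>2|H|$. By fact 3 it contains a circuit. The new Lemma 3.3 gives the conclusion, with $242$ in place of $54$.

### Section 5

Statement (1) holds with $11$ in place of $3$: take an $x$-path to the initial graph of a $y$-path.

In Step 1 of Proposition 5.1, a long legal path in $H_a$ contains a circuit, by fact 3. Let $z$ be a class spanned by this circuit. Its image in $H$ is a legal segment spanning $z$, so $z$ is almost legal for $H\to G$. The detour has length at most $20r+O(1)$ and stays at distance at least $r-O(1)$ from $H$, where the implied constants are absolute.

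In Step 2, use $40\cdot67$ subdivisions in place of $760=40\cdot19$. Then $d(z_s,K_s)\ge r-O(1)$, while Proposition 4.1 requires only $d(z_s,K_s)>r/2+O(1)$. The same contradiction follows once $r$ exceeds an absolute constant.

Step 3 and the thin-triangle argument are unchanged apart from their constants. This proves Theorem C. ∎
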